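\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{fullpage}

\newcommand{\disk}{\mathbb{D}}
\newcommand{\riem}{\Sigma}
\newcommand{\teich}{\mathscr{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tors}{\mathrm{tors}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
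\numberwithin{equation}{section}

\title[Period mappings and growth of torsion]{Period mappings, the scattering determinant, and growth of torsion in hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the period mapping of the universal Teichm\"uller space is a limit of classical period mappings. Along a tower of covers of two compact Riemann surfaces, the singular values of the relative period matrices equidistribute according to the spectral measure of the Schiffer operator of the associated quasicircle. We also show that the von Neumann determinant of the transmission block of the Schippers--Staubach scattering matrix computes the renormalized volume of the quasi-Fuchsian manifold. We use these results to construct closed hyperbolic three-manifolds $M_k$ whose injectivity radii tend to infinity and for which $\log|H_1(M_k;\mathbb{Z})_{\tors}|/\vol(M_k)\to 1/(6\pi)$. This is the rate predicted by Bergeron--Venkatesh, L\^e and L\"uck.
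\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A quasicircle divides the sphere into two domains $\riem_1$ and $\riem_2$, and an $L^2$ harmonic one-form on either domain determines one on the other with the same boundary values. E.~Schippers and W.~Staubach \cite{SS} treat this as a scattering process, on the sphere and on any compact surface. Their scattering matrix is unitary and its blocks are the integral operators of Schiffer. The reflection block $\bT_{1,1}$ is a form of the Grunsky operator, and plays the part of a period matrix. A motivating question in \cite{SS} is why this infinite-dimensional period matrix resembles the classical one so closely. A stated aim of that work is to apply the scattering theory to the geometry of Teichm\"uller space.

In this paper we pursue both matters for quasicircles invariant under a surface group. In that case the resemblance has a direct explanation: the Schiffer operator is the limit of the classical period matrices of finite covers. Moreover, the determinant of the scattering process is the exponential of a hyperbolic volume.

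Classical period matrices carry an integral lattice, so these two facts connect integral homology with volume. Our main application is to the growth of torsion. We obtain closed hyperbolic three-manifolds with injectivity radius tending to infinity, whose torsion homology grows exponentially in the volume at the conjectured rate $1/(6\pi)$.

\subsection{Period matrices and the scattering determinant}

A.~Kirillov and D.~Yuriev \cite{KY} and S.~Nag and D.~Sullivan \cite{NS} attached to a reparametrization of the circle a point of an infinite Siegel disk. L.~Takhtajan and L.-P.~Teo \cite{TT06} proved that on the Weil--Petersson class, the logarithm of the Fredholm determinant of $\bI-\bT_{1,1}^*\bT_{1,1}$ is a multiple of the universal Liouville action. M.~Bridgeman, K.~Bromberg, F.~Vargas Pallete and Y.~Wang \cite{BBVW} interpreted that action as a renormalized volume; see Y.~Luo \cite{Luo} for multiply connected domains. None of this applies to the limit set of a quasi-Fuchsian group, because $\bT_{1,1}$ then commutes with the group and is not compact unless it vanishes. The symmetry does however provide a von Neumann trace $\tau$.

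Let $S$ be a closed oriented surface of genus $g\geq2$ with Teichm\"uller space $\teich$, and let $G=\pi_1(S)$. A \emph{tower} is a decreasing sequence of normal subgroups $G_k$ of $G$, of finite index $N_k$, with trivial intersection. Points $X,Y\in\teich$ lift to complex structures $X_k,Y_k$ on the corresponding covers $S_k$. Let $\bZ_k(X,Y)$ be the period matrix of $X_k$ in the Siegel disk centred at $Y_k$. Let $\bT_{1,1}$ and $\bT_{1,2}$ be the Schiffer operators of the limit set of the quasi-Fuchsian group determined by $X$ and $Y$, and let $V(X,Y)$ be the renormalized volume of its quotient three-manifold. Precise definitions are given below.

\begin{theorem}[Limit of period matrices]\label{th:limit}
For every tower, all $X,Y\in\teich$, and every continuous function $F$ on $[0,1]$,
\[
\lim_{k\to\infty}\frac1{N_k}\Tr F\big(\bZ_k(X,Y)^*\bZ_k(X,Y)\big)=\tau\big(F(\bT_{1,1}^*\bT_{1,1})\big).
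\]
\end{theorem}

\begin{theorem}[Scattering determinant]\label{th:det}
For every tower and all $X,Y\in\teich$,
\[
\frac{V(X,Y)}{3\pi}=-\tau\big(\log \bT_{1,2}^*\bT_{1,2}\big)
=-\lim_{k\to\infty}\frac1{N_k}\log\det\big(\bI-\bZ_k(X,Y)^*\bZ_k(X,Y)\big).
\]
\end{theorem}

Since $V(X,\cdot)$ is a K\"ahler potential for the Weil--Petersson metric \cite{TT03,KS}, Theorem \ref{th:det} is the counterpart for compact surfaces of the determinant formula of Takhtajan and Teo. Theorem \ref{th:limit} is an approximation theorem in the manner of W.~L\"uck \cite{Lu94}. The comparison of the Jacobians of finite covers with the Bergman space of the disk goes back to D.~Kazhdan, and was used by C.~McMullen \cite{Mc} to study the norm of the derivative of the period mapping.

\subsection{Growth of torsion}

For a closed hyperbolic three-manifold $M$ set
\[
t(M)=\frac{\log|H_1(M;\mathbb{Z})_{\tors}|}{\vol(M)}.
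\]
The $L^2$-torsion of $M$ is $-\vol(M)/(6\pi)$; see \cite{LS}. This suggests that $t(M)$ should be near $1/(6\pi)$ when $M$ looks like hyperbolic space on a large scale. N.~Bergeron and A.~Venkatesh \cite{BV} conjectured this for towers of congruence covers, and proved an analogue for strongly acyclic coefficients. T.~L\^e \cite{Le} and L\"uck \cite{Lu16} formulated versions for other towers, and L\^e proved the upper bound.

Lower bounds with integer coefficients have been much harder to obtain. Exponential growth is known for certain cyclic towers over a finite cover (Y.~Liu \cite{Liu}) and for random manifolds of fixed Heegaard genus (H.~Baik et al.\ \cite{Baik}). In both cases the injectivity radius stays bounded. If the injectivity radius is only required to be large at most points, then $t$ can tend to zero (J.~Brock and N.~Dunfield \cite{BD}), or to any other limit by Dehn fillings which create short geodesics (U.~Bader, T.~Gelander and R.~Sauer \cite{BGS}). To our knowledge, no sequence with injectivity radius tending to infinity was known to satisfy even $\liminf t>0$.

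\begin{theorem}[Growth of torsion]\label{th:torsion}
There are closed hyperbolic three-manifolds $M_k$ such that
\[
\inj(M_k)\to\infty\qquad\text{and}\qquad
\frac{\log|H_1(M_k;\mathbb{Z})_{\tors}|}{\vol(M_k)}\to\frac1{6\pi}.
\]
Given any tower of characteristic covers $S_k$ of the surface $S$ of genus two, $M_k$ can be chosen to fibre over the circle with fibre $S_k$, and to cover a bundle with fibre $S$.
\end{theorem}

Here $\inj$ is the minimum of the injectivity radius over the manifold. The bundle covered by $M_k$ depends on $k$. Thus the theorem does not settle the conjectures for covers of one fixed manifold.

The main difficulty is that Theorem \ref{th:det} controls the singular values of a mapping class acting on $H_1(S_k)$, whereas torsion depends on its eigenvalues. We therefore have to rule out cancellation in arbitrarily long products, with $k$ fixed. The cancellation is measured by a harmonic function on a Teichm\"uller disk. By the mean value property, any product can be continued by one of finitely many mapping classes with little loss, and the finite set does not depend on $k$. This use of the mean value property is in the spirit of M.~Herman \cite{He} and of the Kontsevich--Forni formula for sums of Lyapunov exponents; see \cite{Fo,EKZ}.

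\subsection{Outline}

Section \ref{se:prelim} fixes notation and states the results which we quote. Section \ref{se:period} contains the proofs of Theorems \ref{th:limit} and \ref{th:det}. Theorem \ref{th:torsion} is proved in Section \ref{se:torsion}.

\section{Preliminaries}\label{se:prelim}

\subsection{About this section}

We describe the spaces of forms and their traces, the Schiffer operators, and the facts about hyperbolic three-manifolds which will be needed. Nothing in this section is new.

\subsection{Forms and traces}

The Teichm\"uller distance $d$ is normalized so that $\tanh d(X,Y)$ is the least norm $\|\mu\|_\infty$ of the Beltrami differential of a quasiconformal map $Y\to X$ respecting the markings. The genus of $S_k$ is $g_k=N_k(g-1)+1$. We allow the index $k=\infty$, which refers to the universal cover. All covers carry their hyperbolic metrics.

Let $\mathcal{A}(Y_k)$ be the Bergman space of $L^2$ holomorphic one-forms. Let $\bP$ and $\overline{\bP}$ be the orthogonal projections of the space of $L^2$ one-forms onto $\mathcal{A}(Y_k)$ and $\overline{\mathcal{A}(Y_k)}$. The orthogonal complement of $\mathcal{A}(Y_k)$ in the $(1,0)$-forms is the closure of $\partial C_c^\infty$. Since $\|\partial u\|=\|\overline\partial u\|$ for $u\in C_c^\infty$, there is a partial isometry $\bB$ from $(1,0)$-forms to $(0,1)$-forms with
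\[
\bB\,\partial u=\overline\partial u,\qquad \ker\bB=\mathcal{A}(Y_k).
\]
The closed $L^2$ forms are the orthogonal sum of the harmonic forms and the closure of $dC_c^\infty$. Hence, for $a$ of type $(0,1)$ and $b$ of type $(1,0)$,
\begin{equation}\label{eq:closed}
a+b\ \text{ is closed}\quad\Longleftrightarrow\quad a=\overline{\bP}a+\bB b.
\end{equation}
Operators defined on a closed subspace of the one-forms are extended by zero when convenient.

For finite $k$ we write $\tau_k=N_k^{-1}\Tr$. For a $G$-equivariant operator $\mathbf{F}$ on the one-forms of $Y_\infty$, the von Neumann trace is
\[
\tau(\mathbf{F})=\tau_\infty(\mathbf{F})=\Tr(1_{\mathcal{F}}\,\mathbf{F}\,1_{\mathcal{F}}),
\]
where $\mathcal{F}$ is a bounded fundamental domain. On the diagonal, the Bergman kernel of the disk is $1/(4\pi)$ times the hyperbolic area density. Therefore
\begin{equation}\label{eq:dimension}
\tau(\bP)=g-1=\lim_{k\to\infty}\tau_k(\bP),
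\end{equation}
and the same holds for $\overline{\bP}$.

\subsection{Schiffer operators}

Given $X,Y\in\teich$, simultaneous uniformization gives an action of $G$ on the sphere with invariant quasidisks $\riem_1,\riem_2$, such that $\riem_1/G=Y$ and $\riem_2/G$ is the mirror image of $X$. We take $\infty\in\riem_2$ and identify $\riem_1$ with $Y_\infty$. A quasiconformal map $Y\to X$ respecting the markings lifts to a map $\riem_1\to\riem_2$. This lift is the restriction of a quasiconformal reflection $\iota$ in the common boundary.

\begin{definition}
For $j=1,2$ the \emph{Schiffer operator} $\bT_{1,j}:\overline{\mathcal{A}(\riem_1)}\to\mathcal{A}(\riem_j)$ is
\[
\bT_{1,j}(\overline{h}\,d\bar z)(z)=\frac1\pi\iint_{\riem_1}\frac{\overline{h(w)}}{(w-z)^2}\,dA_w\cdot dz,\qquad z\in\riem_j.
\]
Here $dA$ is Lebesgue measure, and a principal value is taken if $j=1$.
\end{definition}

These operators are $G$-equivariant. Unitarity of the scattering matrix \cite[Section 3.5]{SS} gives
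\begin{equation}\label{eq:unitary}
\bT_{1,1}^*\bT_{1,1}+\bT_{1,2}^*\bT_{1,2}=\bI.
\end{equation}
If $\Phi:\riem_1\to\disk$ is a Riemann map, then $\bT_{1,1}$ is also given by the holomorphic kernel
\[
l(z,w)=\frac1\pi\left[\frac1{(w-z)^2}-\frac{\Phi'(w)\Phi'(z)}{(\Phi(w)-\Phi(z))^2}\right];
\]
see \cite[Section 4.4]{SS}. Let $q(X,Y)$ be the Schwarzian derivative of $\Phi^{-1}$, regarded as a quadratic differential on $Y$. In the coordinate of $\riem_1$ it is minus the Schwarzian of $\Phi$, so Taylor expansion gives
\begin{equation}\label{eq:diagonal}
l(z,z)\,dz^2=\frac{q(X,Y)}{6\pi}.
\end{equation}
The map $X\mapsto q(X,Y)$ is the Bers embedding. By Nehari's theorem, $q(X,Y)$ has hyperbolic supremum norm at most $3/2$.

\subsection{Renormalized volume}

The renormalized volume $V(X,Y)$ of the quasi-Fuchsian manifold is a smooth function on $\teich\times\teich$, invariant under the mapping class group. We normalize the additive constant so that $V(X,X)=0$. It differs from the volume of the convex core by an amount bounded in terms of $g$ \cite{Sc}. We use the following properties.

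\begin{enumerate}
\item[(V1)] The derivative of $V(X,\cdot)$ at $Y$ in the direction of a Beltrami differential $\nu$ is $\re\iint_Y\nu\,q(X,Y)\,dA$. See \cite{TT03,KS}, and \cite{BBB} for this normalization.
\item[(V2)] The form $i\partial\overline\partial V(X,\cdot)$ is a fixed positive multiple of the Weil--Petersson form \cite{TT03,KS}.
\item[(V3)] If $\phi$ is pseudo-Anosov, its mapping torus $M_\phi$ is hyperbolic \cite{Th}, and $V(X,\phi^nX)/n\to\vol(M_\phi)$ as $n\to\infty$ \cite{BB,KM}.
\end{enumerate}

\subsection{Kleinian surface groups}

For a pseudo-Anosov class $\phi$, let $Q_\phi$ be the infinite cyclic cover of $M_\phi$ with fundamental group $G$. The following results are used only in Sections \ref{se:upper} and \ref{se:inj}.

\begin{enumerate}
\item[(K1)] If the Teichm\"uller axis of $\phi$ projects into a compact subset $K$ of moduli space, then all closed geodesics of $Q_\phi$ have length at least $\varepsilon(K)>0$. This combines theorems of K.~Rafi \cite{Ra} and Y.~Minsky \cite{Mi}.
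\item[(K2)] Every point of $Q_\phi$ is in the image of a $1$-Lipschitz homotopy equivalence from a closed hyperbolic surface. Indeed, R.~Canary's filling theorem \cite{Ca} and the periodicity of $Q_\phi$ give a simplicial hyperbolic surface through the point. By the Ahlfors--Schwarz lemma, its metric is dominated by the conformal hyperbolic metric.
\item[(K3)] If discrete faithful representations of $G$ in $\mathrm{PSL}_2(\mathbb{C})$ converge algebraically to a representation $\varrho$ without parabolics, then their images converge geometrically to $\varrho(G)$ \cite{Ca,AC}.
\item[(K4)] Fix $Y$. Suppose that measured laminations $\lambda_n$ converge to a minimal filling lamination $\lambda\neq0$, and that the length of $\lambda_n$ on $X_n\in\teich$ tends to zero. Then $q(X_n,Y)$ converges, and its limit depends only on $\lambda$ and $Y$. Indeed, by Bers' inequality and the continuity of length \cite{Br}, $\lambda$ is not realized in any limit point of the sequence in the closure of the Bers slice. It is therefore the ending lamination of that limit, which is unique by the ending lamination theorem \cite{BCM}.
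\end{enumerate}

\section{The period mapping in a tower}\label{se:period}

\subsection{About this section}

We first give one formula which produces both the period matrices of the finite covers and the Schiffer operator. We then record some identities in the finite case, pass to the limit, and differentiate the limiting determinant. A tower is fixed throughout.

\subsection{The period operator}

Let $h:Y\to X$ be a quasiconformal map respecting the markings, with Beltrami differential $\mu$. On each $Y_k$ define $\bM_\mu(a\,d\bar z)=\overline\mu a\,dz$. The pull-backs under $h$ of the elements of $\overline{\mathcal{A}(X_k)}$ are exactly the closed $L^2$ forms $a+\bM_\mu a$ with $a$ of type $(0,1)$. By \eqref{eq:closed}, these are given by
\[
a=(\bI-\bB\bM_\mu)^{-1}\overline\gamma,\qquad\overline\gamma\in\overline{\mathcal{A}(Y_k)}.
\]
The harmonic part of such a form is $\overline\gamma+\bP\bM_\mu a$.

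\begin{definition}
For $k\leq\infty$, the \emph{period operator} $\bZ_k(X,Y):\overline{\mathcal{A}(Y_k)}\to\mathcal{A}(Y_k)$ is
\begin{equation}\label{eq:Z}
\bZ_k(X,Y)=\bP\bM_\mu(\bI-\bB\bM_\mu)^{-1}\overline{\bP}.
\end{equation}
\end{definition}

For finite $k$ its graph is the subspace of $H^1(S_k;\mathbb{C})$ represented by $\overline{\mathcal{A}(X_k)}$. So it is the classical period matrix of $X_k$ in the Siegel disk centred at $Y_k$, and does not depend on $h$.

With $a$ as above, we have $\|a\|^2=\|\overline\gamma\|^2+\|\bB\bM_\mu a\|^2$ and $\|\bM_\mu a\|^2=\|\bZ_k\overline\gamma\|^2+\|\bB\bM_\mu a\|^2$. Since $\|\bM_\mu a\|\leq\|\mu\|_\infty\|a\|$, it follows that
\begin{equation}\label{eq:norm}
\|\bZ_k(X,Y)\|\leq\|\mu\|_\infty.
\end{equation}

On the universal cover we recover the period map of \cite[Section 4.2]{SS} in genus zero.

\begin{proposition}\label{pr:universal}
$\bZ_\infty(X,Y)=-\bT_{1,1}$.
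\end{proposition}

\begin{proof}
Extend $\overline\gamma\in\overline{\mathcal{A}(\riem_1)}$ by zero and let $u$ be its Cauchy transform. Then $u$ has finite Dirichlet integral on the sphere, and
\[
du=\overline\gamma-\bT_{1,1}\overline\gamma\ \text{ on }\riem_1,\qquad du=-\bT_{1,2}\overline\gamma\ \text{ on }\riem_2.
\]
If $v$ is smooth on the sphere, then $v-v\circ\iota$ is continuous, has finite Dirichlet integral, and vanishes on $\partial\riem_1$. So its differential on $\riem_1$ is in the closure of $dC_c^\infty(\riem_1)$. Composition with $\iota$ is bounded in the Dirichlet norm, so by density the same holds for $u$.

Thus $\overline\gamma-\bT_{1,1}\overline\gamma$ is the harmonic part of $\iota^*(du|_{\riem_2})$. Holomorphic forms on $\riem_2$ are anti-holomorphic forms on $X_\infty$, so this harmonic part lies in the graph of $\bZ_\infty$.
\end{proof}

\subsection{Identities for compact surfaces}

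For finite $k$ set
\[
D_k(X,Y)=-\log\det\big(\bI-\bZ_k(X,Y)^*\bZ_k(X,Y)\big).
\]
The next lemma is standard geometry of the Siegel disk. The \emph{Hodge norm} of a cohomology class is the $L^2$ norm of its harmonic representative.

\begin{lemma}\label{le:siegel}
Let $X,X',Y\in\teich$, and write $\bZ=\bZ_k(X,Y)$ and $\bZ'=\bZ_k(X',Y)$.
\begin{enumerate}
\item $D_k$ is symmetric, and
\begin{equation}\label{eq:three}
D_k(X,X')=D_k(X,Y)+D_k(Y,X')+2\log|\det(\bI-\bZ^*\bZ')|.
\end{equation}
The last term is at most $g_k\log4$.
\item $0\leq D_k(X,Y)\leq 2g_k\log\cosh d(X,Y)$.
\item Let $e^{\ell}$ be the norm of the identity of $\bigwedge^{g_k}H^1(S_k;\mathbb{R})$, from the Hodge norm of $X_k$ to that of $Y_k$. Then
\[
D_k(X,Y)\leq2\ell\leq D_k(X,Y)+g_k\log4.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Hermitian form $\langle\alpha,\beta\rangle=-i\iint\alpha\wedge\overline\beta$ on $H^1(S_k;\mathbb{C})$ does not depend on a complex structure. Take bases $(e_i)$ of $\overline{\mathcal{A}(X_k)}$ and $(e_i')$ of $\overline{\mathcal{A}(X'_k)}$. The left side of
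\[
\frac{|\det\langle e_i,e_j'\rangle|^2}{\det\langle e_i,e_j\rangle\,\det\langle e_i',e_j'\rangle}
=\frac{|\det(\bI-\bZ^*\bZ')|^2}{\det(\bI-\bZ^*\bZ)\,\det(\bI-\bZ'^*\bZ')}
\]
is independent of the bases, and the equality follows on writing both spaces as graphs over $\overline{\mathcal{A}(Y_k)}$. The choice $Y=X'$ shows that the left side is $\exp D_k(X,X')$. This gives the symmetry and \eqref{eq:three}. The bounds in (1) and (2) follow from \eqref{eq:norm}.

By the Riemann bilinear relations $\bZ$ is symmetric. Hence $\mathcal{A}(Y_k)$ has an orthonormal basis $(\alpha_j)$ with $\bZ\overline{\alpha_j}=(\tanh r_j)\alpha_j$ and $r_j\geq0$. The real planes spanned by the real and imaginary parts of the $\alpha_j$ are mutually orthogonal for both Hodge norms. On the $j$th plane the identity has singular values $e^{\pm r_j}$. So $\ell=\sum r_j$ and $D_k(X,Y)=2\sum\log\cosh r_j$, which gives (3).
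\end{proof}

\subsection{Passage to the limit}

\begin{lemma}\label{le:words}
Let $\mathbf{F}_k$ be a fixed product of the operators $\bP$, $\overline{\bP}$, $\bB$, $\bM_\mu$ and their adjoints on $Y_k$. Several Beltrami differentials $\mu$ on $Y$, of norm at most one, may occur. If at least one factor is $\bP$ or $\overline{\bP}$, then $\tau_k(\mathbf{F}_k)\to\tau(\mathbf{F}_\infty)$.
\end{lemma}

\begin{proof}
Let $\Delta=2\partial\partial^*$ be the Laplacian on $(1,0)$-forms; its kernel is $\mathcal{A}(Y_k)$. Choose an even function $\chi$ with $0\leq\chi\leq1$ and $\chi(0)=1$, whose Fourier transform is smooth and compactly supported. For $s\geq1$ set
\[
\bP^s=\chi(s\sqrt\Delta),\qquad
\bB^s=\bB(\bI-\bP^s)=2\overline\partial\partial^*\psi_s(\sqrt\Delta),\qquad
\psi_s(x)=\frac{1-\chi(sx)}{x^2}.
\]
Let $\mathbf{F}_k^s$ be obtained from $\mathbf{F}_k$ by replacing $\bP$, $\overline{\bP}$, $\bB$ with $\bP^s$, its conjugate, and $\bB^s$.

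The function $\psi_s$ is integrable and entire of exponential type, so its Fourier transform also has compact support. By finite propagation speed for the wave equation, $\mathbf{F}^s_k$ enlarges supports by a bounded distance. Its action on forms supported in a ball depends only on the geometry and the Beltrami differentials in a ball larger by that distance. The injectivity radius of $Y_k$ tends to infinity. Computing the trace over the $N_k$ translates of a fundamental domain, we conclude that for fixed $s$ and all large $k$,
\begin{equation}\label{eq:local}
\tau_k(\mathbf{F}_k^s)=\tau(\mathbf{F}^s_\infty),\qquad\tau_k(\bP^s)=\tau(\bP^s).
\end{equation}

Now $\bP^s-\bP\geq0$ and $\bB-\bB^s=\bB(\bP^s-\bP)$, and all factors have norm at most one. If there are $n$ factors, then replacing them one at a time gives
\[
|\tau_k(\mathbf{F}_k)-\tau_k(\mathbf{F}_k^s)|\leq n\,\tau_k(\bP^s-\bP),\qquad k\leq\infty.
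\]
By \eqref{eq:dimension} and \eqref{eq:local},
\[
\limsup_{k\to\infty}|\tau_k(\mathbf{F}_k)-\tau(\mathbf{F}_\infty)|\leq2n\,\tau(\bP^s-\bP).
\]
The right side tends to zero as $s\to\infty$ by dominated convergence, because $\chi$ decreases rapidly and the spectral measure of $\Delta$ with respect to $\tau$ has polynomial growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:limit}]
The Neumann series in \eqref{eq:Z} converges in norm uniformly in $k$, and $\tau_k(\overline{\bP})\leq g$. So Lemma \ref{le:words} gives, for all $X,X',Y$ and $m\geq1$,
\begin{equation}\label{eq:moments}
\tau_k\big((\bZ_k(X,Y)^*\bZ_k(X',Y))^m\big)\longrightarrow\tau\big((\bZ_\infty(X,Y)^*\bZ_\infty(X',Y))^m\big).
\end{equation}
Take $X'=X$. Together with \eqref{eq:dimension} and Proposition \ref{pr:universal}, this proves the theorem for polynomials. The general case follows by uniform approximation.
\end{proof}

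\subsection{The determinant and the volume}

\begin{proof}[Proof of Theorem \ref{th:det}]
Set $D(X,Y)=-\tau(\log(\bI-\bT_{1,1}^*\bT_{1,1}))$. By \eqref{eq:unitary} this is the middle expression in the theorem. The bound \eqref{eq:norm} keeps all spectra away from $1$, so Theorem \ref{th:limit} gives $D_k/N_k\to D$. It remains to show that $V=3\pi D$.

Expand the logarithm in \eqref{eq:three} in a power series, divide by $N_k$, and apply \eqref{eq:moments}. We obtain
\[
D(X,X')=D(X,Y)+D(X',Y)+2\re\tau\big(\log(\bI-\bZ_\infty(X,Y)^*\bZ_\infty(X',Y))\big).
\]
Let $X'$ be the deformation of $Y$ by a small Beltrami differential $\nu$. By \eqref{eq:Z},
\[
\bZ_\infty(X',Y)=\bP\bM_\nu\overline{\bP}+O(\|\nu\|_\infty^2),\qquad D(X',Y)=O(\|\nu\|_\infty^2).
\]
Since $\bZ_\infty(X,Y)=-\bT_{1,1}$, it follows that
\[
D(X,X')-D(X,Y)=2\re\tau(\bM_\nu^*\bT_{1,1}\overline{\bP})+O(\|\nu\|_\infty^2).
\]
The operator $\bM_\nu^*\bT_{1,1}\overline{\bP}$ has kernel $\nu(z)l(z,w)$. Its trace is its Hilbert--Schmidt pairing with $\overline{\bP}$ relative to $\tau$. By the reproducing property of the Bergman kernel and \eqref{eq:diagonal}, this is
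\[
\iint_{\mathcal{F}}\nu(z)\,l(z,z)\,dA=\frac1{6\pi}\iint_Y\nu\,q(X,Y)\,dA.
\]
Comparing with (V1), we see that $V(X,\cdot)-3\pi D(X,\cdot)$ has derivative zero everywhere. It vanishes at $X$, and $\teich$ is connected.
\end{proof}

Lemma \ref{le:siegel} now passes to the limit.

\begin{corollary}\label{co:volume}
For all $X,X',Y\in\teich$,
\begin{gather*}
0\leq V(X,Y)=V(Y,X)\leq6\pi(g-1)\log\cosh d(X,Y),\\
V(X,X')\leq V(X,Y)+V(Y,X')+3\pi(g-1)\log4.
\end{gather*}
\end{corollary}

\begin{remark}
The non-negativity of $V$ is known; see \cite{BBB}. Together with (V3), the upper bound recovers the inequality of S.~Kojima and G.~McShane \cite{KM} with the same constant: $\vol(M_\phi)$ is at most $3\pi|\chi(S)|$ times the entropy of $\phi$.
\end{remark}

\section{Growth of torsion}\label{se:torsion}

\subsection{Assumptions throughout this section}

From now on $g=2$, and the subgroups $G_k$ are characteristic. For instance, $G_k$ may be the intersection of all subgroups of index at most $k$. Every mapping class then lifts to $S_k$, so $D_k$ is invariant under the mapping class group. Since $g_k\leq2N_k$, we have $g_k\log4\leq3N_k$. Lemma \ref{le:siegel} and Corollary \ref{co:volume} give
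\begin{align}
|D_k(X,Y)-D_k(X,Y')|&\leq(4d(Y,Y')+3)N_k,\label{eq:lip}\\
V(X,Y)\leq6\pi d(X,Y),\qquad V(X,X')&\leq V(X,Y)+V(Y,X')+14.\label{eq:tri}
\end{align}

Let $o\in\teich$ be the L-shaped translation surface made of three unit squares. We identify its Teichm\"uller disk with $\disk$, so that $z\in\disk$ has Beltrami differential $z\mu_0$ on $o$ for a fixed $\mu_0$, and $o=0$. Let $H$ be the group of mapping classes of its orientation-preserving affine automorphisms. We use the following standard facts; see \cite{GJ}.

\begin{enumerate}
\item $H$ acts on $\disk$ with finite kernel, as a conjugate of a finite index subgroup of $\mathrm{PSL}_2(\mathbb{Z})$.
\item A hyperbolic element of $H$ is pseudo-Anosov, and its axis in $\disk$ is its Teichm\"uller axis.
\item Points of $\partial\disk$ correspond to directions on the surface. The points which are not cusps correspond to irrational slopes. These directions have no saddle connections, so their laminations are minimal and filling.
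\item The rotation through a right angle is an element $\sigma\in H$, acting by $z\mapsto-z$.
\end{enumerate}

For $w\in H$ we abbreviate $V(w)=V(o,wo)$ and $D_k(w)=D_k(o,wo)$.

\subsection{A semigroup of pseudo-Anosov classes}

Given $L>0$, let $Y_\theta\in\disk$ be the point at distance $L$ from $o$ in the direction $\theta$. We write $|E|$ for the normalized Lebesgue measure of a set $E$ of directions.

\begin{lemma}\label{le:alphabet}
There are constants $c,\eta,r>0$ with the following property. For every sufficiently large $L$ there are a finite set $\W\subset H$ and a set $E$ of directions with $|E|\geq\eta$, such that
\begin{enumerate}
\item for each $\theta\in E$ there is a $w\in\W$ with $d(Y_\theta,wo)\leq r$;
\item $V(w)\geq cL$ and $d(o,wo)\geq L-r$ for all $w\in\W$;
\item for all $w,w'\in\W$, the angle at $o$ between $w^{-1}o$ and $w'o$ is at least $\pi/4$.
\end{enumerate}
\end{lemma}

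\begin{proof}
Large circles about $o$ equidistribute in the finite-area orbifold $H\backslash\disk$ \cite{EM}. By (V2), the hyperbolic Laplacian of $V(o,\cdot)$ on $\disk$ is positive, continuous and $H$-invariant. So its averages over large circles are bounded below by a positive constant. Its integral over a large ball is therefore at least a constant times the circumference. By Green's formula, there is a $c>0$ such that the mean of $V(o,Y_\theta)$ is at least $4cL$ for large $L$.

Since $V(o,Y_\theta)\leq6\pi L$, the set where $V(o,Y_\theta)\geq2cL$ has measure at least $c/(3\pi)$. By equidistribution again, there is an $r$ such that for large $L$, the set where $d(Y_\theta,Ho)>r$ has measure at most $c/(6\pi)$. Thus on a set of measure at least $c/(6\pi)$ we have $V(o,Y_\theta)\geq2cL$, and can choose $w_\theta\in H$ measurably with $d(Y_\theta,w_\theta o)\leq r$. Only finitely many elements occur. By \eqref{eq:tri}, they satisfy (2) when $L$ is large.

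Divide the circle of directions into eight equal arcs. On a subset $E$ of measure at least $\eta=c/(384\pi)$, the directions of $w_\theta^{-1}o$ lie in a single arc $I$, and those of $w_\theta o$ lie in a single arc $J$. If $I$ and $J$ are equal or adjacent, replace every $w_\theta$ with $w_\theta\sigma$. This leaves $w_\theta o$ unchanged and replaces $I$ with the opposite arc. Then $\W=\{w_\theta:\theta\in E\}$ satisfies (3) as well.
\end{proof}

A \emph{word} is a finite sequence $u=w_1\cdots w_n$ of elements of $\W$, and $|u|=n$ is its length. We use the same symbol for the product in $H$. The path through the points $w_1\cdots w_jo$ consists of geodesic segments of length at least $L-r$, meeting at angles at least $\pi/4$. We always take $L$ so large that such paths are uniform quasigeodesics. Since $\W$ is finite, stability of quasigeodesics has the following consequences.

\begin{enumerate}
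\item[(W1)] Every non-empty word is pseudo-Anosov. Its axis lies within a distance of $Ho$ which depends only on $\W$.
\item[(W2)] The set $\mathcal{X}=\{u^{-1}o:u\text{ a word}\}$ does not accumulate at any cusp. Indeed, its accumulation points are endpoints of rays which stay a bounded distance from $Ho$.
\item[(W3)] If $u$ and $u'$ have the same last $j$ letters, then the Euclidean distance between $u^{-1}o$ and $u'^{-1}o$ tends to zero as $j\to\infty$, uniformly in $u$ and $u'$.
\end{enumerate}

Choose a lift to $S_k$ of each element of $\W$. This determines a lift of each word $u$, whose action on $H_1(S_k;\mathbb{Z})$ we denote by $A_k(u)$. Define
\[
m_k(u)=\sum_\lambda\log\max(1,|\lambda|),\qquad
\ell_k(u)=\log\big\|\textstyle\bigwedge^{g_k}A_k(u)\big\|.
\]
The sum is over the eigenvalues of $A_k(u)$, and the norm is induced by the Hodge norm at $o$ and Poincar\'e duality. Since $A_k(u)$ is symplectic, $e^{m_k(u)}$ is the spectral radius of $\bigwedge^{g_k}A_k(u)$. By Lemma \ref{le:siegel}(3),
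\begin{equation}\label{eq:ell}
D_k(u)\leq2\ell_k(u)\leq D_k(u)+3N_k.
\end{equation}

\subsection{The lower bound}

The next lemma is the central step. Its constant is independent of $L$, $k$ and $X$.

\begin{lemma}[Continuation lemma]\label{le:continue}
Let $C=3/\eta+8r+6$. For every finite $k$ and every $X\in\teich$ there is a $w\in\W$ such that
\[
D_k(X,wo)\geq D_k(X,o)+D_k(w)-CN_k.
\]
\end{lemma}

\begin{proof}
For $Y\in\disk$, equation \eqref{eq:three} gives
\[
f(Y):=D_k(X,Y)-D_k(X,o)-D_k(o,Y)=2\log\big|\det\big(\bI-\bZ_k(X,o)^*\bZ_k(Y,o)\big)\big|.
\]
By \eqref{eq:Z} the determinant is an anti-holomorphic function of $Y\in\disk$, and by \eqref{eq:norm} it has no zeros. So $f$ is harmonic. Also $f(o)=0$ and $f\leq3N_k$.

The mean of $f(Y_\theta)$ is therefore zero, and so $f(Y_\theta)\geq-3N_k/\eta$ for some $\theta\in E$. Take $w\in\W$ with $d(Y_\theta,wo)\leq r$. Two applications of \eqref{eq:lip} give $f(wo)\geq f(Y_\theta)-(8r+6)N_k$.
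\end{proof}

To pass from norms to eigenvalues we use the theorem of M.~Berger and Y.~Wang \cite{BW}. It states that for a finite set of square matrices,
\begin{equation}\label{eq:BW}
\lim_{n\to\infty}\max\|B_1\cdots B_n\|^{1/n}=\limsup_{n\to\infty}\max\operatorname{spr}(B_1\cdots B_n)^{1/n}.
\end{equation}
Here $\operatorname{spr}$ is the spectral radius, and the maxima are over all products of $n$ matrices from the set.

\begin{proposition}\label{pr:lower}
Let $0<\delta<1$, and let $L$ be sufficiently large in terms of $\delta$. Then for every sufficiently large $k$ there is a non-empty word $u$ such that
\[
\frac{m_k(u)}{N_k}\geq(1-\delta)\frac{\vol(M_u)}{6\pi}\qquad\text{and}\qquad\frac{m_k(u)}{N_k}\geq|u|.
\]
\end{proposition}

\begin{proof}
Since $\W$ is finite, Theorem \ref{th:det} shows that for large $k$,
\[
D_k(w)\geq N_k\big(V(w)/(3\pi)-1\big)\qquad\text{for all }w\in\W.
\]
Fix such a $k$. Choose letters $w_1,w_2,\ldots$ successively, obtaining $w_{n+1}$ from Lemma \ref{le:continue} with $X=(w_1\cdots w_n)^{-1}o$. By the invariance of $D_k$ and \eqref{eq:ell}, for every $n$ we have
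\[
2\ell_k(w_1\cdots w_n)\geq D_k(w_1\cdots w_n)\geq N_k\sum_{j=1}^n\Big(\frac{V(w_j)}{3\pi}-C-1\Big).
\]
Thus the matrices
\[
B_w=\exp\Big(-N_k\Big(\frac{V(w)}{6\pi}-\frac{C+1}2\Big)\Big)\,{\textstyle\bigwedge^{g_k}}A_k(w),\qquad w\in\W,
\]
have products of every length with norm at least one. By \eqref{eq:BW}, there is a non-empty word $u=v_1\cdots v_n$ with $\operatorname{spr}(B_{v_1}\cdots B_{v_n})\geq e^{-n}$. For this word,
\[
\frac{m_k(u)}{N_k}\geq\sum_{j=1}^n\Big(\frac{V(v_j)}{6\pi}-\frac{C+3}2\Big).
\]
On the other hand, (V3) and \eqref{eq:tri} give $\vol(M_u)\leq\sum_{j=1}^n(V(v_j)+14)$. Since $V(v_j)\geq cL$ and $C$ does not depend on $L$, both claims hold once $L$ is large.
\end{proof}

\subsection{The upper bound}\label{se:upper}

For a fixed word, the opposite inequality is of the type proved by L\^e \cite{Le}. Our word depends on $k$, so we need an estimate which is uniform over all words. It comes from an approximate additivity of the volume.

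\begin{lemma}\label{le:additive}
Fix $\W$. There are numbers $a_p$ with $a_p/p\to0$ such that
\[
|V(uv)-V(u)-V(v)|\leq a_{|v|}
\]
for all words $u$ and $v$.
\end{lemma}

\begin{proof}
For $w\in\W$ and $X\in\disk$ set $b_w(X)=V(X,wo)-V(X,o)$. We claim that $b_w$ has a limit at every $\xi\in\partial\disk$ which is not a cusp.

Let $X_n\to\xi$. Let $\lambda_n$ be the directional foliation of the translation surface which is contracted along the ray from $o$ to $X_n$, with its Euclidean transverse measure. The $\lambda_n$ converge to the foliation of the direction $\xi$, whose lamination is minimal and filling. The extremal length of $\lambda_n$ on $X_n$ is a constant times $e^{-2d(o,X_n)}$, so its hyperbolic length tends to zero. By (K4), for every $Y$ the differentials $q(X_n,Y)$ have a limit depending only on $\xi$ and $Y$. By (V1), $b_w(X_n)$ is an integral of these differentials along a fixed path from $o$ to $wo$. Nehari's bound and dominated convergence prove the claim.

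By (W2), each $b_w$ therefore extends continuously to the compact closure of $\mathcal{X}$ in $\overline\disk$. Let $\varepsilon_j$ be the supremum of $|b_w(u^{-1}o)-b_w(u'^{-1}o)|$ over $w\in\W$ and over words $u,u'$ with the same last $j$ letters. The $\varepsilon_j$ are finite, and tend to zero by (W3). For $v=v_1\cdots v_p$, the invariance of $V$ gives
\[
V(uv)-V(u)=\sum_{j=1}^pb_{v_j}\big((uv_1\cdots v_{j-1})^{-1}o\big).
\]
Subtracting the same identity with $u$ empty proves the lemma, with $a_p=\varepsilon_0+\cdots+\varepsilon_{p-1}$.
\end{proof}

\begin{proposition}\label{pr:upper}
Fix $\W$ and $\delta>0$. For all sufficiently large $k$, every non-empty word $u$ satisfies
\[
\frac{m_k(u)}{N_k}\leq\frac{\vol(M_u)}{6\pi}+\delta|u|.
\]
\end{proposition}

\begin{proof}
Choose $p$ with $a_p/(6\pi)+2\leq\delta p$. There are finitely many words $v$ of length $p$. By Theorem \ref{th:det} and \eqref{eq:ell}, for large $k$ they all satisfy $\ell_k(v)\leq N_k(V(v)/(6\pi)+2)$.

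Cut $u^{pn}$ into $n|u|$ consecutive words $v$ of length $p$. Submultiplicativity of the norm and Lemma \ref{le:additive} give
\[
\frac{pn\,m_k(u)}{N_k}\leq\sum_v\frac{\ell_k(v)}{N_k}
\leq\frac{V(u^{pn})}{6\pi}+n|u|\Big(\frac{a_p}{6\pi}+2\Big).
\]
Divide by $pn$, let $n\to\infty$, and apply (V3).
\end{proof}

\subsection{The injectivity radius}\label{se:inj}

\begin{proposition}\label{pr:inj}
Fix $\W$ and $R>0$. For all sufficiently large $k$ and every non-empty word $u$, each non-trivial element of $G_k$ has translation length greater than $R$ in $Q_u$.
\end{proposition}

\begin{proof}
By (W1) and (K1), there is an $\varepsilon>0$ such that all closed geodesics in all the $Q_u$ have length at least $\varepsilon$. Suppose the claim is false. Then there are $k_i\to\infty$, words $u_i$, and non-trivial $\gamma_i\in G_{k_i}$ whose geodesics in $Q_{u_i}$ have length at most $R$.

Choose a point $x_i$ on the $i$th geodesic, and a hyperbolic surface through $x_i$ as in (K2). These surfaces have systole at least $\varepsilon$, so by Mumford's theorem they lie in a compact subset of moduli space. Hence we can identify $\pi_1(Q_{u_i},x_i)$ with $G$ in such a way that a fixed generating set is represented by loops of bounded length. The new identification differs from the old one by an automorphism of $G$, which preserves $G_{k_i}$. So the geodesic loop at $x_i$ still represents a non-trivial element of $G_{k_i}$, which we again call $\gamma_i$.

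Lift $x_i$ to a fixed point of $\mathbb{H}^3$, and let $\varrho_i:G\to\mathrm{PSL}_2(\mathbb{C})$ be the holonomy. After passing to a subsequence, $\varrho_i$ converges algebraically to a representation $\varrho$, and $\varrho_i(\gamma_i)$ converges. Every non-trivial element has translation length at least $\varepsilon$ under $\varrho$, so there are no parabolics. By (K3), $\varrho_i(\gamma_i)\to\varrho(\gamma)$ for some $\gamma\in G$.

It follows that $\varrho_i(\gamma^{-1}\gamma_i)$ tends to the identity. The lower bound $\varepsilon$ forces $\gamma_i=\gamma$ for large $i$. Then $\gamma$ is a non-trivial element of $\bigcap_kG_k$, a contradiction.
\end{proof}

\subsection{Construction of the manifolds}

The last ingredient is the well-known relation between torsion in cyclic covers and Mahler measure; see \cite{SW}. We include a proof of the form which we need.

\begin{lemma}\label{le:mahler}
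Let $A\in\mathrm{GL}_s(\mathbb{Z})$, and let $m=\sum_\lambda\log\max(1,|\lambda|)$, summed over its eigenvalues. Then
\[
\limsup_{n\to\infty}\frac1n\log\big|\operatorname{coker}(A^n-I)_{\tors}\big|=m.
\]
\end{lemma}

\begin{proof}
The order of the torsion divides every non-zero minor of $A^n-I$ of maximal size. Each singular value of $A^n-I$ exceeds the corresponding one of $A^n$ by at most one. So the order is at most $2^s\max_j\|\bigwedge^jA^n\|$, which gives the upper bound.

Split $\mathbb{Q}^s$ into two invariant subspaces, so that no eigenvalue on the first is a root of unity and all eigenvalues on the second are. Let $\Lambda$ and $\Lambda'$ be their intersections with $\mathbb{Z}^s$, and let $b$ be the index of $\Lambda\oplus\Lambda'$. The kernel of
\[
\Lambda/(A^n-I)\Lambda\longrightarrow\operatorname{coker}(A^n-I)
\]
is annihilated by $b$, so it has order at most $b^s$. The group on the left has order $\prod|\lambda^n-1|$, taken over the eigenvalues on $\Lambda$. By equidistribution of irrational rotations, there are infinitely many $n$ for which all the factors with $|\lambda|=1$ exceed a fixed positive number. For these $n$ the product is at least a constant times $e^{nm}$.
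\end{proof}

\begin{proof}[Proof of Theorem \ref{th:torsion}]
Let $0<\delta<1$. Choose $L$ as in Proposition \ref{pr:lower}; this fixes $\W$. Let $k$ be large enough for Propositions \ref{pr:lower}, \ref{pr:upper} and \ref{pr:inj}, with $R=2/\delta$. Let $u$ be the word given by Proposition \ref{pr:lower}. Since $|u|\leq m_k(u)/N_k$, the lower and upper bounds combine to give
\begin{equation}\label{eq:ratio}
\frac{1-\delta}{6\pi}\leq\frac{m_k(u)}{N_k\vol(M_u)}\leq\frac1{6\pi(1-\delta)}.
\end{equation}

Let $M^{(n)}$ be the mapping torus of the $n$th power of the lift of $u$ to $S_k$. It covers $M_u$ with degree $nN_k$, so it is a closed hyperbolic manifold of volume $nN_k\vol(M_u)$. Its first homology is
\[
H_1(M^{(n)};\mathbb{Z})=\mathbb{Z}\oplus\operatorname{coker}(A_k(u)^n-I).
\]
By Lemma \ref{le:mahler}, there are arbitrarily large $n$ for which $t(M^{(n)})$ is within $\delta$ of the middle term of \eqref{eq:ratio}.

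Consider a closed geodesic of $M^{(n)}$. If its class lies in the fibre group $G_k$, then its length exceeds $R$ by Proposition \ref{pr:inj}. Otherwise its image in $M_u$ winds at least $n$ times around the base circle. A smooth fibration of $M_u$ is Lipschitz, so the length is then at least $n$ times a positive constant depending only on $u$. Thus $\inj(M^{(n)})\geq1/\delta$ for large $n$.

We have shown that for each $\delta$ and all sufficiently large $k$ there is a manifold $M$ of the required form, with fibre $S_k$, such that
\[
\inj(M)\geq\frac1\delta,\qquad\frac{1-\delta}{6\pi}-\delta\leq t(M)\leq\frac1{6\pi(1-\delta)}+\delta.
\]
Letting $\delta$ tend to zero sufficiently slowly as $k\to\infty$ completes the proof.
\end{proof}

\end{document}
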